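\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Fuk}{\mathcal{F}\mathrm{uk}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
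\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Non-existence of phantoms on log Calabi--Yau surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a smooth rational projective surface $Y$ carries an anticanonical cycle $D$, then every non-zero admissible subcategory of $D^b\Coh(Y)$ has non-zero Hochschild homology. These surfaces, which include all smooth projective toric surfaces, therefore have no phantoms, and their exceptional collections of maximal length are full. The same holds for toric surfaces with isolated orbifold points, and for the directed Fukaya category of any graded exact Lefschetz fibration on a four-manifold. Following Hacking and Keating, we view restriction to $D$ as passage to curves on a punctured surface, where we apply a categorical analogue of Stallings' theorem on nilpotent quotients.
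\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a smooth rational projective surface $Y$ over $\bC$ whose anticanonical system contains a singular nodal curve $D$. Such a pair is called a log Calabi--Yau surface with maximal boundary. Examples include every smooth projective toric surface, and its blow-ups at arbitrarily many points of the toric boundary.

This article asks whether $Y$ can carry a \emph{phantom}: a non-zero admissible subcategory of $D^b\Coh(Y)$ whose Hochschild homology and Grothendieck group vanish. Kuznetsov conjectured that Hochschild homology detects admissible subcategories of any smooth projective variety \cite[Section 9]{Kuz}. This fails in general \cite{GO,BGKS}, and Krah showed that it fails on a rational surface \cite{Krah}. We show that it holds for log Calabi--Yau surfaces.

\begin{theorem}\label{thm:main}
(Theorem \ref{thm:logCY} and Corollary \ref{cor:full}.)
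Let $(Y,D)$ be any log Calabi--Yau surface with maximal boundary, and let $N=\rk K_0(Y)$. Then:
\begin{itemize}
\item every non-zero admissible subcategory $\A\subset D^b\Coh(Y)$ has $\HH_*(\A)\neq0$ and $\rk K_0(\A)>0$, so there are no phantoms or quasi-phantoms on $Y$;
\item every exceptional collection of length $N$ in $D^b\Coh(Y)$ is full;
\item a chain of admissible subcategories of $D^b\Coh(Y)$ has at most $N$ strict inclusions.
\end{itemize}
\end{theorem}

\subsection{Relation with earlier results on phantoms}

\subsubsection{Non-existence}
Pirozhkov proved that del Pezzo surfaces have no phantoms \cite{Pir}. Borisov and Kemboi treated blow-ups of $\bP^2$ at very general points of a smooth cubic \cite{BK}. The strongest result that we know of is due to Ma, Xiong and Yang: a surface with a \emph{smooth} anticanonical curve has no phantoms (\cite{MXY1}; see also the introduction of \cite{MXY2}).

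A smooth rational curve of self-intersection at most $-3$ is a component of every anticanonical divisor, so none of these results applies to a surface containing one. In particular they cover only sixteen smooth toric surfaces. To our knowledge, Theorem \ref{thm:main} is new even for the Hirzebruch surfaces $\bF_n$ with $n\geq3$.

\subsubsection{Existence}
Krah's phantom lives on the blow-up of $\bP^2$ at ten general points. Kemboi et al.\ conjectured that there is one on the blow-up of $\bF_n$ at $6+\max\{3,n\}$ general points \cite[Conjecture 4.11]{KKL}. This was proved for $n\geq3$ by He, Liu, Sheng and Zhou \cite{HLSZ}. Theorem \ref{thm:main} shows that their number of points is optimal.

\begin{theorem}\label{thm:threshold}
(Section \ref{sec:Hirzebruch}.)
Let $n\geq3$. The blow-up of $\bF_n$ at $m$ general points carries a phantom if and only if $m\geq n+6$.
\end{theorem}

\subsection{Orbifolds and Lefschetz fibrations}
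The proof takes place on the mirror of $D$, which is a punctured torus, but it makes no use of the genus. This gives two further results.

\begin{theorem}\label{thm:further}
(Theorems \ref{thm:logCY} and \ref{thm:Lefschetz}.)
Every non-zero admissible subcategory of each of the following categories has non-zero Hochschild homology:
\begin{itemize}
\item $D^b\Coh(Y)$, where $(Y,D)$ is an orbifold log Calabi--Yau surface (Definition \ref{def:orbifold}), for instance the canonical smooth stack of any projective toric surface;
\item $D^b\Fuk^{\to}(w)$, where $w\colon M\to\bC$ is a graded exact Lefschetz fibration on a connected four-manifold, with fibre of any genus.
\end{itemize}
\end{theorem}

\subsection{Strategy of the proof}
Our starting point is the idea behind Hacking and Keating's proof of homological mirror symmetry \cite{HK}. They restrict objects of $D^b\Coh(Y)$ to $D$, and use the equivalence of Lekili and Polishchuk \cite{LP1} to regard the restrictions as curves on a punctured torus $\Sigma$. Restriction to $D$ then plays the role of the functor sending a Lefschetz thimble to its vanishing cycle, and the two functors fit into the same exact triangle of bimodules, due to Seidel \cite{Sei2}. Hacking and Keating apply this to exceptional collections of line bundles. We apply it to an arbitrary admissible subcategory $\A$. We only need the mirror of $D$, so there is no condition on the complex structure of $Y$.

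Restriction to an anticanonical curve is also the main tool in \cite{Pir}, which uses the autoequivalence of the curve associated to $\A$ by Addington \cite{Add}. On an elliptic curve, an autoequivalence which is trivial on numerical $K$-theory sends points to shifts of points. On a reducible cycle this fails, since the autoequivalence group sees the mapping class group of $\Sigma$ \cite{Opp}, Torelli subgroup included. We therefore need an invariant finer than the homology of $\Sigma$.

The following analogy suggests one. Suppose that $\A$ came from a fibration over a disc, with fibre $\Sigma$ and total space $M$. Then $\HH_*(\A)=0$ would say that $H_*(M,\Sigma;\bC)=0$. By a theorem of Stallings \cite{Sta}, every unipotent local system on $\Sigma$ would extend over $M$. Such local systems detect every loop in $\Sigma$, because $\pi_1(\Sigma)$ is free.

The proof is a categorical version of this argument. Write $F$ for restriction from $\A$ to a partially wrapped Fukaya category of $\Sigma$, and $R$ for its right adjoint. If $\HH_*(\A)=0$, we show that $FR$ commutes with tensoring by any unipotent local system (Proposition \ref{prop:Stallings}). A local system is trivial on an arc $P$, so it must also be trivial on $FR(P)$. But $FR(P)$ is a sum of closed curves, and this forces it to vanish (Proposition \ref{prop:detect}). Since arcs generate, $F=0$, and then $\A=0$.

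\subsection*{Structure of the paper}
Section \ref{sec:boundary} proves the analogue of Stallings' theorem. Section \ref{sec:curves} recalls the algebraic model for curves on $\Sigma$, and computes the action of local systems on it. These are combined in Section \ref{sec:proof}. Section \ref{sec:applications} contains the applications to exceptional collections and to Hirzebruch surfaces.

\section{Restriction to the boundary}\label{sec:boundary}

\subsection{Smooth and proper categories}
By a category we mean an idempotent-complete pretriangulated dg category over $\bC$. We write $\A(a,b)$ for a morphism complex, and $\Fun(\A,\B)$ for the triangulated category of quasi-functors. Composition of functors is exact in each variable. We use the following standard facts about a smooth and proper category $\A$; see \cite{Toe,TV,Orl,Kuz}.
\begin{itemize}
\item The assignment $\Phi\mapsto\A(-,\Phi(-))$ embeds $\Fun(\A,\A)$ fully faithfully in the derived category of $\A$-bimodules. It takes $\id$ to the diagonal bimodule, and the Serre functor $S_\A$ to the dual bimodule $\A^\vee\colon(a,b)\mapsto\A(b,a)^\vee$.
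\item Any functor from $\A$ to a proper category has a right adjoint.
\item The components of a semiorthogonal decomposition of $\A$ are admissible, smooth and proper, and $\HH_*(\A)$ is the direct sum of their Hochschild homologies.
\end{itemize}

\begin{lemma}\label{lem:HH}
If $\A$ is smooth and proper and $\HH_*(\A)=0$, then $\Hom(\id,S_\A[j])=0$ in $\Fun(\A,\A)$ for all $j\in\bZ$.
\end{lemma}

\begin{proof}
Let $\A^e=\A^{\mathrm{op}}\otimes\A$. The tensor--Hom adjunction gives $\mathrm{RHom}_{\A^e}(\A,\A^\vee)\cong(\A\otimes^{L}_{\A^e}\A)^\vee$, which is the dual of the Hochschild complex.
\end{proof}

\subsection{Boundary functors}

\begin{definition}\label{def:boundary}
Let $\X$ be smooth and proper, and let $\W$ be proper. A functor $F\colon\X\to\W$ is a \emph{boundary functor} if its action on morphisms fits into an exact triangle of $\X$-bimodules
\begin{equation}\label{eq:triangle}
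\X(b,a)^\vee[-2]\longrightarrow\X(a,b)\stackrel{F}{\longrightarrow}\W(Fa,Fb)\longrightarrow\X(b,a)^\vee[-1].
\end{equation}
Equivalently, if $R$ is the right adjoint of $F$, the cone of the unit $\id\to RF$ is isomorphic to $S_\X[-1]$.
\end{definition}

This is the structure shared by the two sides of the mirror correspondence in \cite[Section 4]{HK}. It is a weak form of a relative Calabi--Yau structure \cite{BrD}.

\begin{lemma}\label{lem:restrict}
The restriction of a boundary functor to an admissible subcategory $\A\subset\X$ is a boundary functor.
\end{lemma}

\begin{proof}
The category $\A$ is smooth and proper, and is full in $\X$. Restrict \eqref{eq:triangle} to $a,b\in\A$.
\end{proof}

\subsection{Lifting unipotent functors}

\begin{definition}
An endofunctor of $\W$ is \emph{unipotent} if it lies in the triangulated subcategory of $\Fun(\W,\W)$ generated by the identity.
\end{definition}

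\begin{proposition}\label{prop:Stallings}
Let $F\colon\A\to\W$ be a boundary functor with right adjoint $R$, and suppose that $\HH_*(\A)=0$. For every unipotent endofunctor $U$ of $\W$, there is an endofunctor $\tilde U$ of $\A$ such that $F\tilde U\cong UF$ and $\tilde UR\cong RU$. In particular,
\[
U\circ FR\cong FR\circ U.
\]
\end{proposition}

\begin{proof}
Let $\eta\colon\id\to RF$ and $\varepsilon\colon FR\to\id$ be the unit and counit. Let $\mathcal I$ and $\mathcal S$ be the triangulated subcategories of $\Fun(\A,\A)$ generated by $\id$ and by $S_\A$ respectively. By Lemma \ref{lem:HH},
\begin{equation}\label{eq:orth}
\Hom(\mathcal I,\mathcal S)=0.
\end{equation}
Any morphism $v\colon\tilde U\to RUF$ determines two further morphisms
\[
\alpha_v\colon F\tilde U\xrightarrow{\,Fv\,}FRUF\xrightarrow{\,\varepsilon UF\,}UF,
\qquad
\beta_v\colon\tilde UR\xrightarrow{\,vR\,}RUFR\xrightarrow{\,RU\varepsilon\,}RU.
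\]
Call $v$ a \emph{lift} of $U$ if $\tilde U\in\mathcal I$, $\Cone(v)\in\mathcal S$, and both $\alpha_v$ and $\beta_v$ are isomorphisms. We claim that every unipotent functor has a lift.

The unit $\eta$ is a lift of the identity. Indeed, its cone is $S_\A[-1]$, and $\alpha_\eta$ and $\beta_\eta$ are identity maps by the triangle identities of the adjunction. A shift of a lift is a lift, so it remains to deal with cones.

Let $U_1\xrightarrow{f}U_2\to U_3\to U_1[1]$ be an exact triangle, and let $v_i\colon\tilde U_i\to RU_iF$ be lifts for $i=1,2$. The composite
\[
\tilde U_1\xrightarrow{\,v_1\,}RU_1F\xrightarrow{\,RfF\,}RU_2F\longrightarrow\Cone(v_2)
\]
vanishes by \eqref{eq:orth}. Hence there is $g\colon\tilde U_1\to\tilde U_2$ with $v_2\circ g=RfF\circ v_1$. By the $3\times3$ lemma, this square extends to a morphism of exact triangles
\begin{equation}\label{eq:ladder}
\vcenter{\xymatrix{
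\tilde U_1\ar[r]^{g}\ar[d]^{v_1}&\tilde U_2\ar[r]\ar[d]^{v_2}&\tilde U_3\ar[r]\ar[d]^{v_3}&\tilde U_1[1]\ar[d]\\
RU_1F\ar[r]&RU_2F\ar[r]&RU_3F\ar[r]&RU_1F[1]
}}
\end{equation}
in which $\Cone(v_3)$ is the cone of a morphism $\Cone(v_1)\to\Cone(v_2)$. Thus $\tilde U_3\in\mathcal I$ and $\Cone(v_3)\in\mathcal S$.

Compose \eqref{eq:ladder} with $F$ on the left, and follow it by $\varepsilon UF$, which is a natural transformation between exact functors of $U$. The result is a morphism of exact triangles with components $\alpha_{v_1},\alpha_{v_2},\alpha_{v_3}$. The first two are isomorphisms, so the third is too. Composing with $R$ on the right and using $RU\varepsilon$ shows in the same way that $\beta_{v_3}$ is an isomorphism. So $v_3$ is a lift of $U_3$, which proves the claim.

Finally, a lift of $U$ gives $UFR\cong F\tilde UR\cong FRU$.
\end{proof}

\section{Curves on the mirror fibre}\label{sec:curves}

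We use the description of partially wrapped Fukaya categories of surfaces by graded gentle algebras \cite{HKK,OPS}. Everything that we need can be stated algebraically.

\subsection{Strings and bands}

\begin{definition}\label{def:gentle}
Let $Q$ be a finite quiver with no oriented cycles, with $\bZ$-graded arrows. Suppose that we are given a family of paths in $Q$, called \emph{threads} and possibly of length zero, such that each arrow lies on exactly one thread and each vertex lies on exactly two. The associated \emph{directed gentle algebra} $\Lambda$ is the quotient of $\bC Q$ by the paths of length two which are not contained in a thread.
\end{definition}

These are the graded gentle algebras with acyclic quiver: the threads of positive length are the maximal non-zero paths. Geometrically, the vertices are arcs which cut a surface into discs, and the threads are the boundary intervals on which these arcs end.

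The category $\Perf(\Lambda)$ is proper. It consists of twisted complexes on objects $P_v$, one for each vertex, and a path from $u$ to $v$ is a morphism $P_u\to P_v$.

A \emph{letter} is a subpath $p$ of a thread, of positive length, or its formal inverse $p^{-1}$. A \emph{string} is a sequence of vertices $v_0,\ldots,v_m$, with $m\geq0$, together with letters $\sigma_i$ from $v_{i-1}$ to $v_i$, such that consecutive letters lie on different threads. A \emph{band} is a string with $m\geq1$ and $v_m=v_0$, for which $\sigma_m$ and $\sigma_1$ also lie on different threads, and which is not a proper power. A \emph{grading} is a choice of integers $d_i$ such that the path underlying $\sigma_i$ has degree one as a morphism between $P_{v_{i-1}}[d_{i-1}]$ and $P_{v_i}[d_i]$. For a band we require $d_m=d_0$.

A graded string defines a \emph{string complex} $\bigoplus_{i=0}^mP_{v_i}[d_i]$, whose differential is the sum of the paths underlying the letters. There are only countably many of these.

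Given a graded band $\gamma$, choose finite-dimensional vector spaces $V_i$ and isomorphisms $t_i\colon V_{i-1}\to V_i$, for $i\in\bZ/m$. Form the twisted complex
\[
\bigoplus_{i\in\bZ/m}V_i\otimes P_{v_i}[d_i],
\]
whose differential has a component $t_i\otimes p$ if $\sigma_i=p$, and a component $t_i^{-1}\otimes p$ if $\sigma_i=p^{-1}$. Up to isomorphism, it depends only on $\gamma$ and the conjugacy class of the monodromy $t=t_m\cdots t_1$. We call it the \emph{band complex} $B(\gamma,t)$. Note that $B(\gamma,t\oplus t')\cong B(\gamma,t)\oplus B(\gamma,t')$.

\begin{theorem}\label{thm:classification}
(Bekkert--Merklen \cite[Theorem 3]{BM}; Haiden--Katzarkov--Kontsevich \cite[Theorem 4.3]{HKK}.)
The indecomposable objects of $\Perf(\Lambda)$ are precisely the string complexes, and the band complexes $B(\gamma,t)$ for which $t$ is a single Jordan block.
\end{theorem}

The first reference treats the case where all arrows have degree zero, which suffices for Theorem \ref{thm:main}. The second treats the graded case, with strings and bands described as arcs and closed curves; see \cite[Section 2]{OPS} for the dictionary. As $\Perf(\Lambda)$ is proper and idempotent-complete, it has the Krull--Schmidt property.

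\subsection{Closed objects}

\begin{definition}
An object of $\Perf(\Lambda)$ is \emph{closed} if it is a direct sum of band complexes.
\end{definition}

The next lemma is well known. Geometrically, the functors in its proof count the ends of a curve on each boundary interval.

\begin{lemma}\label{lem:thick}
The closed objects form a thick subcategory of $\Perf(\Lambda)$.
\end{lemma}

\begin{proof}
For each thread $s$, define an exact functor $\mu_s\colon\Perf(\Lambda)\to\Perf(\bC)$ as follows. It sends $P_v$ to a one-dimensional graded vector space if $v$ lies on $s$, and to zero otherwise. It sends the arrows of $s$ to isomorphisms of the appropriate degrees, and all other arrows to zero. This respects the relations of $\Lambda$. Let $\mu=\bigoplus_s\mu_s$.

Suppose that $E$ is a string or band complex. Then $\mu(E)$ has one summand for each pair $(i,s)$, where $s$ is one of the two threads through $v_i$. If the letter $\sigma_i$ lies on $s$, it contributes to the differential an isomorphism between the summands $(i-1,s)$ and $(i,s)$. Consecutive letters lie on different threads, so no summand is used twice.

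For a band every summand is used, and $\mu(E)$ is acyclic. For a string exactly two summands are left over, and $\mu(E)\neq0$. By Theorem \ref{thm:classification}, the closed objects are therefore exactly the kernel of $\mu$.
\end{proof}

\subsection{Twisting by unipotent local systems}
Let $\Pi$ be the free group on the arrows of $Q$. A \emph{unipotent local system} of rank $r$ is a homomorphism $\rho$ from $\Pi$ to the group of upper unitriangular $r\times r$ matrices. It defines an endofunctor $U_\rho$ of $\Perf(\Lambda)$ by
\[
U_\rho(P_v)=\bC^r\otimes P_v,\qquad U_\rho(p)=\rho(p)\otimes p\quad\text{for each path }p.
\]
This is well defined because the relations of $\Lambda$ are monomial.

\begin{lemma}\label{lem:twist}
The functor $U_\rho$ is unipotent. For a graded band $\gamma$ with letters $\sigma_1,\ldots,\sigma_m$, set $\rho(\gamma)=\rho(\sigma_m\cdots\sigma_1)$. Then
\[
U_\rho\big(B(\gamma,t)\big)\cong B\big(\gamma,\,t\otimes\rho(\gamma)\big).
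\]
\end{lemma}

\begin{proof}
The standard flag of $\bC^r$ is preserved by $\rho$, and $\Pi$ acts trivially on its successive quotients. This gives a filtration of the bimodule of $U_\rho$ whose $r$ quotients are copies of the diagonal bimodule. Hence $U_\rho$ is unipotent. Applying $U_\rho$ to a band complex replaces $V_i$ by $V_i\otimes\bC^r$ and $t_i$ by $t_i\otimes\rho(\sigma_i)$, which gives the formula.
\end{proof}

\begin{lemma}\label{lem:Magnus}
For every band $\gamma$ there is a unipotent local system $\rho$ with $\rho(\gamma)\neq1$.
\end{lemma}

\begin{proof}
Consecutive letters of $\gamma$ lie on different threads, so they have no arrow in common. Thus $\sigma_m\cdots\sigma_1$ is a non-empty reduced word in $\Pi$. Write it as $a_1^{e_1}\cdots a_l^{e_l}$, where the $a_j$ are arrows, $a_j\neq a_{j+1}$ and $e_j\neq0$.

We now use Magnus' argument \cite{Mag}. Take the free associative algebra on variables $x_a$, one for each arrow, modulo the monomials of degree greater than $l$. Let $a\in\Pi$ act on it by left multiplication by $1+x_a$. This action is unitriangular when the monomials are ordered by decreasing degree. The coefficient of $x_{a_1}\cdots x_{a_l}$ in $(1+x_{a_1})^{e_1}\cdots(1+x_{a_l})^{e_l}$ is $e_1\cdots e_l\neq0$, so the word acts non-trivially.
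\end{proof}

\begin{proposition}\label{prop:detect}
Let $E\in\Perf(\Lambda)$ be closed. Suppose that $U_\rho(E)\cong E^{\oplus\rk\rho}$ for every unipotent local system $\rho$. Then $E=0$.
\end{proposition}

\begin{proof}
Consider the exact functor $\Perf(\Lambda)\to\Perf(\bC)$ which sends each $P_v$ to $\bC$ and each arrow to zero. Define the \emph{size} of an object to be the total dimension of the cohomology of its image. If $\gamma$ has $m$ letters and $t$ is an $n\times n$ matrix, then $B(\gamma,t)$ has size $mn$.

Suppose that $E\neq0$. Let $B(\gamma,t)$ be an indecomposable summand of $E$ of the largest size, say $mn$ as above. Then $t=\lambda\exp(J)$, where $\lambda\in\bC^\times$, $J^n=0$ and $J^{n-1}\neq0$. By Lemma \ref{lem:Magnus}, we can choose $\rho$ so that $\rho(\gamma)=\exp(K)$ with $K$ nilpotent and non-zero. We have $t\otimes\rho(\gamma)=\lambda\exp(J\otimes1+1\otimes K)$, and
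\[
(J\otimes1+1\otimes K)^n=\sum_{j=1}^n\binom nj J^{n-j}\otimes K^j.
\]
This is non-zero, because $1,J,\ldots,J^{n-1}$ are linearly independent and $K\neq0$. So $t\otimes\rho(\gamma)$ has a Jordan block of dimension greater than $n$.

By Lemma \ref{lem:twist} and Theorem \ref{thm:classification}, $U_\rho(E)$ has an indecomposable summand of size greater than $mn$. By the Krull--Schmidt property, $E^{\oplus\rk\rho}$ has none. This is a contradiction.
\end{proof}

\section{Proof of non-vanishing}\label{sec:proof}

\subsection{Boundary functors with closed values}

\begin{theorem}\label{thm:general}
Let $\X$ be a smooth and proper category, $\Lambda$ a directed gentle algebra, and $F\colon\X\to\Perf(\Lambda)$ a boundary functor. Suppose that:
\begin{itemize}
\item[(a)] $F(x)$ is closed for every $x\in\X$;
\item[(b)] $\X$ is split-generated by indecomposable objects $x$ with $F(x)\neq0$.
\end{itemize}
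Then any admissible subcategory $\A\subset\X$ with $\HH_*(\A)=0$ is zero.
\end{theorem}

\begin{proof}
\emph{Step 1: $F$ vanishes on $\A$.}
By Lemma \ref{lem:restrict}, the restriction $F_\A$ of $F$ to $\A$ is a boundary functor. Let $R\colon\Perf(\Lambda)\to\A$ be its right adjoint. Fix a vertex $v$, and set $E=F_\A R(P_v)$. This object is closed by (a).

Let $\rho$ be a unipotent local system of rank $r$. By Lemma \ref{lem:twist} and Proposition \ref{prop:Stallings},
\[
U_\rho(E)\cong F_\A R\big(U_\rho(P_v)\big)=F_\A R\big(P_v^{\oplus r}\big)\cong E^{\oplus r}.
\]
Proposition \ref{prop:detect} gives $E=0$. By adjunction, $\Hom(RP_v,RP_v)\cong\Hom(E,P_v)=0$, so $RP_v=0$. The $P_v$ generate $\Perf(\Lambda)$, so $R$ vanishes on all objects. For $a\in\A$ we get $\Hom(Fa,Fa)\cong\Hom(a,RFa)=0$, that is, $Fa=0$.

\emph{Step 2: $\A$ is zero.}
Let $a\in\A$ and $b\in\X$. By Step 1 and \eqref{eq:triangle}, $\X(a,b)\cong\X(b,a)^\vee[-2]$. Hence the right orthogonal $\A^\perp$ is also left orthogonal to $\A$. Every $x\in\X$ lies in an exact triangle $a\to x\to b\to a[1]$ with $a\in\A$ and $b\in\A^\perp$. The last map must vanish, so $x\cong a\oplus b$.

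If $x$ is indecomposable and $F(x)\neq0$, it follows that $x\in\A^\perp$. By (b), $\A^\perp=\X$, and so $\A=0$.
\end{proof}

\subsection{Log Calabi--Yau surfaces}
We treat surfaces and orbifolds together. Following \cite{LP2}, a \emph{balloon ring} is a cycle of $k\geq1$ rational curves, with trivial stabilisers away from the nodes, such that each node is locally the quotient of $\{xy=0\}$ by $\mu_r$ acting as $\zeta\cdot(x,y)=(\zeta^qx,\zeta y)$. Here $r\geq1$ and $q\in(\bZ/r)^\times$ may depend on the node.

\begin{definition}\label{def:orbifold}
An \emph{orbifold log Calabi--Yau surface} is a pair $(Y,D)$ where:
\begin{itemize}
\item $Y$ is a connected smooth proper Deligne--Mumford surface, with projective coarse space and finitely many points with non-trivial stabiliser;
\item $D\subset Y$ is a balloon ring with $\cO_Y(-D)\cong\omega_Y$.
\end{itemize}
\end{definition}

A log Calabi--Yau surface with maximal boundary is an example, with all stabilisers trivial. So is the canonical smooth stack of a projective toric surface, with its toric boundary. The category $D^b\Coh(Y)$ is smooth and proper \cite{BLS}, has Serre functor $-\otimes\omega_Y[2]$ \cite{Nir}, and is generated by vector bundles \cite{Tot}.

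We use mirror symmetry for $D$ in the following form.

\begin{theorem}\label{thm:embedding}
(Burban--Drozd \cite{BuD}; Lekili--Polishchuk \cite[Theorem 1.2.3 and Section 4]{LP2}.)
For any balloon ring $D$, there is a directed gentle algebra $\Lambda$, concentrated in degree zero, and a fully faithful functor $\Psi\colon\Perf(D)\to\Perf(\Lambda)$.
\end{theorem}

The first reference treats ordinary cycles. The functor $\Psi$ is given by tensoring with a locally projective module over the Auslander order of $D$, and then taking derived morphisms from a full strong exceptional collection of modules over that order. Both steps are defined at the dg level.

\begin{example}
If $D$ is an irreducible nodal curve, then $Q$ has three vertices, with arrows $a,b$ from the first to the second and $x,y$ from the second to the third. The threads are $xa$ and $yb$. The skyscraper sheaves of smooth points of $D$ are sent to band complexes on $y^{-1}x$.
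\end{example}

\begin{lemma}\label{lem:closed}
Every object in the image of $\Psi$ is closed.
\end{lemma}

This is implicit in \cite{LP2}. We give a proof which uses only the statement of Theorem \ref{thm:embedding}.

\begin{proof}
The category $\Perf(D)$ is split-generated by countably many line bundles $L_j$. For an ordinary cycle one can take the powers of an ample line bundle; in general, see \cite[Lemma 1.2.2 and the proof of Theorem 1.2.3]{LP2}.

The line bundles of multidegree zero on the coarse space of $D$ form a copy of $\bC^\times$. They pull back to pairwise non-isomorphic line bundles $N_\lambda$ on $D$, by the projection formula. For fixed $j$, the objects $\Psi(L_j\otimes N_\lambda)$ are therefore pairwise non-isomorphic. They are indecomposable, since their degree zero endomorphisms are scalars.

There are only countably many string complexes, so we can choose $\lambda$ such that $\Psi(L_j\otimes N_\lambda)$ is a band complex for every $j$. Tensoring with $N_\lambda$ is an autoequivalence, so the $L_j\otimes N_\lambda$ also split-generate $\Perf(D)$. Now apply Lemma \ref{lem:thick}.
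\end{proof}

\begin{theorem}\label{thm:logCY}
Let $(Y,D)$ be an orbifold log Calabi--Yau surface. Then every non-zero admissible subcategory of $D^b\Coh(Y)$ has non-zero Hochschild homology.
\end{theorem}

\begin{proof}
Let $\X=D^b\Coh(Y)$, let $i\colon D\to Y$ be the inclusion, and set $F=\Psi\circ Li^*$. Since $\Psi$ is fully faithful, adjunction and the projection formula give isomorphisms of $\X$-bimodules
\[
\mathrm{RHom}_\Lambda(Fa,Fb)\cong\mathrm{RHom}_D(Li^*a,Li^*b)\cong\X(a,\,b\otimes^L i_*\cO_D).
\]
Under these, the action of $F$ on morphisms is induced by $\cO_Y\to i_*\cO_D$, which has kernel $\omega_Y$. By Serre duality, $\X(a,b\otimes\omega_Y)\cong\X(b,a)^\vee[-2]$. This gives the triangle \eqref{eq:triangle}, so $F$ is a boundary functor.

Condition (a) of Theorem \ref{thm:general} holds by Lemma \ref{lem:closed}. For (b), note that $\X$ is generated by indecomposable vector bundles, and these have non-zero restriction to $D$ because $Y$ is connected.
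\end{proof}

\subsection{Lefschetz fibrations}
Let $w\colon M\to\bC$ be an exact Lefschetz fibration in the sense of \cite{Sei1}, where $M$ is connected and four-dimensional. Its fibre $\Sigma$ is a connected surface with non-empty boundary. Assume that $w$ is graded, meaning that the square of the canonical bundle of $M$ has been trivialised.

Fix a distinguished collection of vanishing cycles $L_0,\ldots,L_n$. Let $\B$ be the full subcategory of $\Fuk(\Sigma)$ on the corresponding branes, with coefficients in $\bC$, and let $\Fuk^\to(w)\subset\B$ be the directed subcategory. We use two known facts.
\begin{itemize}
\item[(F1)] The quotient bimodule $\B/\Fuk^\to(w)$ is quasi-isomorphic to $\Fuk^\to(w)^\vee[-1]$. See \cite{Sei2}, and the account in \cite[Section 4.5]{HK}.
\item[(F2)] Place stops on every boundary component of $\Sigma$, and choose disjoint graded arcs which cut $\Sigma$ into discs containing one stop each. Then the partially wrapped Fukaya category is $\Perf(\Lambda)$, where $\Lambda$ is the graded gentle algebra of boundary paths between the arcs which avoid the stops. It contains $\Fuk(\Sigma)$ as a full subcategory, with closed curves corresponding to band complexes. See \cite[Sections 3 and 4]{HKK} and \cite[Introduction and Section 2]{LP2}.
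\end{itemize}

\begin{theorem}\label{thm:Lefschetz}
Every non-zero admissible subcategory of $D^b\Fuk^\to(w)$ has non-zero Hochschild homology.
\end{theorem}

\begin{proof}
We first arrange for $\Lambda$ in (F2) to be directed. Present $\Sigma$ as a simple branched cover of the disc, of degree at least two. Take the stops to be the preimages of one boundary point. Join the branch points by disjoint paths to other boundary points, and number these paths in the order in which their ends occur after the chosen point.

The preimage of each path has one component which double covers it, and this is an arc in $\Sigma$. These arcs cut $\Sigma$ into the sheets of the cover, each of which is a disc with one stop. A boundary path which avoids the stops strictly increases the index of the arc. Thus the quiver has no oriented cycles.

The category $\X=D^b\Fuk^\to(w)$ is smooth and proper, as it is generated by the exceptional collection of thimbles. The inclusion $\Fuk^\to(w)\subset\B$ and (F2) give a functor $F\colon\X\to\Perf(\Lambda)$. It is a boundary functor by (F1), since bimodules over $\X$ are determined by their restrictions to the generators.

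Each thimble is indecomposable, and is sent by $F$ to its vanishing cycle, which is non-zero and closed. This gives condition (b) of Theorem \ref{thm:general}, and condition (a) follows by Lemma \ref{lem:thick}.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Exceptional collections and chains of subcategories}

\begin{corollary}\label{cor:full}
Let $\X$ be one of the categories in Theorem \ref{thm:logCY} or \ref{thm:Lefschetz}, and let $N=\dim\HH_*(\X)$.
\begin{itemize}
\item[(a)] Every exceptional collection of length $N$ in $\X$ is full.
\item[(b)] A chain of admissible subcategories of $\X$ has at most $N$ strict inclusions.
\item[(c)] If $\X=D^b\Coh(Y)$ for a log Calabi--Yau surface $(Y,D)$ with maximal boundary, then $N=\rk K_0(Y)$, and $\rk K_0(\A)>0$ for every non-zero admissible $\A\subset\X$.
\end{itemize}
\end{corollary}

\begin{proof}
Suppose that $\A\subsetneq\A'$ are admissible. The orthogonal of $\A$ in $\A'$ is a non-zero admissible subcategory of $\X$, so it has non-zero Hochschild homology. By additivity, $\dim\HH_*(\A)<\dim\HH_*(\A')$. This gives (b). It also gives (a), because an exceptional collection of length $N$ generates an admissible subcategory with $N$-dimensional Hochschild homology.

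For (c), the rational surface $Y$ has a full exceptional collection, so the Chern character $K_0(Y)\otimes\bC\to\HH_*(Y)$ is an isomorphism. The Chern character is compatible with semiorthogonal decompositions. Hence $\rk K_0(\A)=\dim\HH_*(\A)$ for every admissible $\A$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\subsection{Blow-ups of Hirzebruch surfaces}\label{sec:Hirzebruch}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
The main theorem of \cite{HLSZ} gives a phantom on the blow-up of $\bF_n$ at any $n+6$ points in a non-empty Zariski open set of configurations. Pullback to a further blow-up is fully faithful with admissible image. This proves existence for $m\geq n+6$.

Now let $m\leq n+5$. Write $C$ for the negative section and $f$ for the fibre class, so that $-K_{\bF_n}=2C+(n+2)f$. The class $H=C+(n+2)f$ is very ample, with $\dim|H|=n+5$, $H\cdot f=1$ and $H\cdot C=2$. A general $C'\in|H|$ is therefore a smooth rational curve meeting $C$ transversally at two points, and $C+C'$ is an anticanonical cycle.

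Consider the pairs consisting of an $m$-tuple of points imposing independent conditions on $|H|$, and a member of $|H|$ through them. These form a $\bP^{n+5-m}$-bundle over a dense open subset of $(\bF_n)^m$, which is irreducible of dimension $n+5+m$. The fibres of its projection to $|H|$ have dimension at most $m$, so that projection is dominant.

It follows that $m$ general points lie on $C'\setminus C$ for some $C'$ as above. The strict transform of $C+C'$ is then an anticanonical cycle on the blow-up, and Theorem \ref{thm:logCY} applies.
\end{proof}

\begin{remark}
Together with \cite{MXY1}, Theorem \ref{thm:main} shows that a rational surface with a phantom has no anticanonical divisor with normal crossings. We do not know whether it can have an anticanonical divisor with worse singularities, or with multiple components. Proposition \ref{prop:Stallings} makes no use of the singularities of $D$, but Proposition \ref{prop:detect} relies on the model by curves on a surface.
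\end{remark}

\end{document}
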